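\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\eM}{\operatorname{M}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\vre}{\varepsilon}
\newcommand{\nd}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Universality of uniformly B.A. systems of linear forms]
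{Universality and undecidability for sets of uniformly badly approximable
systems of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Bad_{m,n}(c)$ be the set of $m\times n$ matrices whose approximation
constant, with respect to a given pair of norms, is at least $c$. We determine
which numbers occur as its Hausdorff dimension when $c$ is algebraic and the
unit balls are polytopes with algebraic vertices: they are exactly the
nonnegative lower limits of computable sequences of rationals. In one fixed
dimension, every effectively closed subset of the Cantor set is realized by such
a set, and no algorithm can decide whether $\Bad_{n,n}(1)$ is empty. The proofs
combine a covering construction, which confines all matrices of the set to a
prescribed affine family, with a simulation of register machines by units of
$\Q(\sqrt6)$.
\end{abstract}

\maketitle

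\section{Introduction}

Fix a norm $f$ on $\R^m$ and a norm $g$ on $\R^n$. We regard a real $m\times n$
matrix $A$ as a system of $m$ linear forms in $n$ variables.

\begin{defn}
For $c>0$, let $\Bad_{m,n}(c)$ be the set of matrices $A$ such that
\begin{equation}\label{defbad}
g(q)^n f(Aq-p)^m\ge c\qquad\text{for all }q\in\Z^n\ssm\{0\},\ p\in\Z^m.
\end{equation}
When $m=n$ and $c=1$ we denote this set by $\Bad(f,g)$.
\end{defn}

The union of these sets over $c>0$ has dimension\footnote{We write $\dim$ for
Hausdorff dimension and $\dim_P$ for packing dimension. The empty set has
dimension $0$.} $mn$ by a theorem of W.\ Schmidt \cite{Sc}. The size of an
individual set is a finer matter. For $m=n=1$ continued fractions give a good
hold on it. J.\ Kurzweil \cite{Ku} and D.\ Hensley \cite{He} found the behavior
of the dimension as $c\to0$, individual dimensions have been computed to a
hundred digits \cite{JP}, and the Markov and Lagrange spectra can be approximated
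in polynomial time \cite{DMM}. In higher dimensions, R.\ Broderick and D.\
Kleinbock \cite{BK} and S.\ Weil \cite{W} bounded the codimension for small $c$.
It was conjectured in \cite{BK} to be asymptotic to a multiple of $c$. D.\
Simmons \cite{Si} proved such a formula for all norms, allowing finitely many
exceptions in \eqref{defbad}.

It is pointed out in \cite{BK} that the higher-dimensional problem comes without
the simple symbolic model on which the one-dimensional results rest. Recent work
on the Lagrange spectrum \cite{Kl,CWZ} has had to get around the same difficulty.
For a given $c$ which is not small, there is no known general way to describe
$\Bad_{m,n}(c)$, to compute its dimension, or to tell whether it is empty.

We show that no such general method exists, and we find exactly which
dimensions occur. Call a norm \emph{polyhedral over} a field $\F\subset\R$ if
its unit ball is a polytope whose vertices have coordinates in $\F$. Over the
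real algebraic numbers such a norm is a finite object, so it can be the input of
an algorithm.

\begin{thm}\label{thmdim}
A real number equals $\dim\big(\Bad_{m,n}(c)\big)$ for some $m,n$, some algebraic
$c>0$ and some norms polyhedral over the real algebraic numbers if and only if it
is nonnegative and is the lower limit of a computable sequence of rationals.

Moreover, for every $D\in\N$ there are $n$ and a norm $g$ on $\R^n$, polyhedral
over $\Q(\sqrt6)$, with the following property. From a program for a sequence of
rationals $r_j\in[0,D]$ one can compute a norm $f$ on $\R^n$, polyhedral over
$\Q(\sqrt6)$, such that
$$\dim\big(\Bad(f,g)\big)=\liminf_{j\to\infty}r_j,\qquad
\dim_P\big(\Bad(f,g)\big)=\limsup_{j\to\infty}r_j .$$
\end{thm}

The sets themselves are as varied as their dimensions. They are invariant under
$A\mapsto-A$ and under integer translations, so we view $\Bad(f,g)$ as a
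symmetric compact subset of the torus $\eM_n(\R)/\eM_n(\Z)$. A set
$P\subset\{0,1\}^\N$ is \emph{effectively closed} if some program lists finite
words so that $P$ consists of the sequences beginning with none of them.

\begin{thm}\label{thmuniv}
There are $n$ and a norm $g$ on $\R^n$, polyhedral over $\Q(\sqrt6)$, with the
following property. From a program defining an effectively closed set $P$ one can
compute a norm $f$ on $\R^n$, polyhedral over $\Q(\sqrt6)$, for which there is a
homeomorphism
$$P\times\{\pm1\}\longrightarrow\Bad(f,g)/\eM_n(\Z)$$
that is computable in both directions.
\end{thm}

\begin{cor}\label{cor}
For norms polyhedral over $\Q(\sqrt6)$, each of the following holds in some fixed
dimension $n$.
\begin{enumerate}
\item No algorithm decides, given the norms, whether $\Bad_{n,n}(1)$ is empty.
\item For some norms $\Bad_{n,n}(1)$ is nonempty but contains no matrix with
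computable entries.
\item For some norms $\dim\big(\Bad_{n,n}(1)\big)$ is not a computable number.
\item For some norms $\Bad_{n,n}(1)$ has Hausdorff dimension $0$ and packing
dimension $1$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), list the empty word if and when a given Turing machine halts. For (2),
take a nonempty effectively closed set without computable points (see
\cite{JS}). For (3), let $r_j$ be the sum of $2^{-e}$ over those $1\le e\le j$
for which the $e$th machine halts within $j$ steps. For (4), let $r_j$ alternate
between $0$ and $1$.
\end{proof}

The norms in these results are built for the purpose and $n$ is large. We make no
claim about the supremum or Euclidean norms. Our proof also uses \eqref{defbad}
for every $q$, as in the definition of \cite{BK}. It does not settle the
corresponding questions for the variant with finitely many exceptions.

The main difficulty is that the norms are our only parameters, while $A$ ranges
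over all matrices. We have to control every solution of \eqref{defbad}, including
those with no algebraic structure. This is done in \S\ref{secembed}. If $g(q)=1$,
then \eqref{defbad} says that $Aq$ is not covered by the integer translates of
the open unit ball of $f$. We construct a convex body whose translates cover
everything except finitely many prescribed polytopes. After adding variables,
finitely many vectors $q$ then force $A$ to have the form $\pm(A_0\oplus B)$,
where $B$ is fixed and $A_0$ satisfies linear conditions of our choice. The
resulting Theorem \ref{embed} does not involve computability.

In \S\ref{secsim} we choose an affine family $A_0(\theta)$ on which
\eqref{defbad} says that an orbit of a hyperbolic toral automorphism avoids
certain holes. The holes compare the time until the next occurrence of one digit
with the time since the last occurrence of another. That is enough to run a
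register machine.

Theorem \ref{thmdim} is modeled on the description of the entropies of
multidimensional shifts of finite type by M.\ Hochman and T.\ Meyerovitch
\cite{HM}. The class of numbers in it was studied in \cite{ZW}, and the easy
`only if' part is a general fact about effectively compact sets; compare
\cite{MV}. Several of our tools are also borrowed. Simulation of machines by
piecewise linear dynamics goes back to C.\ Moore \cite{Mo}, subshifts cut out by
holes are studied in \cite{BKT}, and our digit expansion is an arithmetic coding
in the sense of \cite{SV}. The matrix $B$ is found by the classical device of
averaging over congruence sublattices \cite{R}.

\medskip
\noindent\emph{Notation.} Put $\alpha=\sqrt6$, $\F=\Q(\alpha)$ and
$\cO=\Z[\alpha]$. A bar denotes conjugation in $\F$. From now on `polyhedral'
means polyhedral over $\F$. We write $|\cdot|$, $|\cdot|_1$, $|\cdot|_2$ for the
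supremum, $\ell^1$ and Euclidean norms, $\T=\R/\Z$, and $\nd t$ for the distance
from $t$ to $\Z$. Note that $|\xi||\bar\xi|\ge1$ for every nonzero vector $\xi$
with entries in $\cO$. We use Hoeffding's inequality \cite{Ho}: a sum of $N$
independent random variables, each confined to an interval of length $1$, differs
from its mean by at least $\lambda N$ with probability at most
$2e^{-2\lambda^2N}$.

\section{An embedding theorem}\label{secembed}

The purpose of this section is to prove the following.

\begin{thm}\label{embed}
Let $f_0,g_0$ be polyhedral norms on $\R^r$, let $q_1,\dots,q_L\in\Z^r$ be a list
containing the standard basis, and let $J\ge2r$. There exist $N$, a matrix
$B\in\eM_N(\F)$ with irrational diagonal entries, and a polyhedral norm $g$ on
$\R^{r+N}$ with the following property. Let $C_1,\dots,C_L\subset\R^r$ be
nonempty polytopes of diameter less than $1/3$ in the supremum norm, each defined
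by at most $J$ linear inequalities over $\F$. Then one can compute a polyhedral
norm $f$ on $\R^{r+N}$ such that, modulo integer matrices,
$$\Bad(f,g)=\pm\big\{A_0\oplus B:\ A_0\in\Bad(f_0,g_0),\
A_0q_k\in C_k+\Z^r\text{ for all }k\big\}.$$
\end{thm}

Replacing $(f_0,g_0)$ by $(f_0/\lambda,\lambda g_0)$ for a large integer
$\lambda$, we assume that
\begin{equation}\label{scale}
f_0<1\ \text{ on }[-2,2]^r,\qquad g_0\ge3\ \text{ on }\Z^r\ssm\{0\}.
\end{equation}
We take $N=Ls$, where $s$ is sufficiently large in terms of $f_0$, $g_0$, the
$q_k$ and $J$. Implied constants in this section do not depend on $s$. For
$y\in\R^r\times\R^N$ we write $y=(y^0,y')$.

\subsection{The norm on the denominators}
Denote the standard basis of $\Z^N$ by $e_{k,j}$, where $1\le k\le L$ and
$1\le j\le s$. Put
$$a_{k,j}=3ks+j\quad(0\le j<s),\qquad a_{k,s}=3ks+s+k,$$
and define vectors in $\Z^r\times\Z^N$ by
$$e_{k,0}=q_k-\sum_{j=1}^se_{k,j},\qquad
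e_*=\sum_{k=1}^L\sum_{j=0}^sa_{k,j}e_{k,j}.$$
Let $E$ consist of $e_*$ and all $e_{k,j}$ with $0\le j\le s$. It generates
$\Z^{r+N}$. Call $(\lambda_e)\in\R^E$ a \emph{relation} if
$\sum\lambda_ee'=0$. Relations form a space of dimension $L+1$, so they are
exactly the vectors
\begin{equation}\label{rel}
\lambda_*=-u,\qquad\lambda_{k,j}=ua_{k,j}+t_k\qquad(u,t_1,\dots,t_L\in\R).
\end{equation}

Let $g$ be the norm whose unit ball is the convex hull of
$\{g_0\le1\}\times\{0\}$ and $\pm E$. Let $h$ be the norm on $\R^N$ whose unit
ball is the convex hull of the vectors $\pm e'$, $e\in E$. Clearly
$g(y)\ge h(y')$.

\begin{lem}\label{denom}
The following hold.
\begin{enumerate}
\item $g(y,0)=g_0(y)$ for $y\in\R^r$.
\item $g(e)=1$ for $e\in E$.
\item If $q\in\Z^{r+N}$, $q'\ne0$ and $q\notin\pm E$, then $g(q)\ge1.9$.
\item Let $\tau:\Z^{r+N}\to\Z^N$ be a homomorphism and $\sigma$ a permutation of
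$E$, with $\tau(e)\in\{\pm\sigma(e)'\}$ for all $e\in E$. Then $\tau$ or $-\tau$
is the projection $q\mapsto q'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $(y,0)=(y_1,0)+\sum\lambda_ee$. Then $\lambda$ has the form
\eqref{rel}, and $y=y_1+\sum t_kq_k$. Let $d=\lfloor s/2\rfloor$. For $0\le j<d$
we have
$$dt_k=a_{k,j+d}\lambda_{k,j}-a_{k,j}\lambda_{k,j+d}.$$
Summing over $j$ gives $\sum_j|\lambda_{k,j}|\gg s|t_k|$. So for large $s$ we get
$g_0(y)\le g_0(y_1)+\sum|\lambda_e|$, and hence $g_0(y)\le g(y,0)$. The opposite
inequality is trivial.

(2) It is enough to show $h(e')\ge1$. This is true for $e_*$, because $e_*'$ has
the largest Euclidean length among the $e'$. Given $k,j$, choose indices
$j_1,j_2,j_3$, distinct from each other and from $j$, with
$a_{k,j}+a_{k,j_1}=a_{k,j_2}+a_{k,j_3}$. For $j<s$ one can use
$j\pm3,j\pm1,j\pm2$, and for $j=s$ one can use $0,s-1,k+1$. The functional
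$\lambda_{k,j}+\lambda_{k,j_1}-\lambda_{k,j_2}-\lambda_{k,j_3}$ vanishes on
relations. It therefore defines a functional on $\R^N$, which equals $1$ at
$e_{k,j}'$ and is at most $1$ on the unit ball of $h$.

(3) We may assume $h(q')<1.9$. Write $q'=\sum\lambda_ee'$ with
$\sum|\lambda_e|<1.9$, and $\lambda_*=n_*+\eta$ with $n_*\in\Z$, $|\eta|\le1/2$.
Since $q'$ is also an integer combination of the $e_{k,j}'$, \eqref{rel} gives
$$\lambda_{k,j}\equiv t_k-\eta a_{k,j}\pmod 1$$
for some real $t_k$. If $1\le d\le s/20$, there are at least $s/4$ disjoint pairs
$\{j,j+d\}$ in $\{0,\dots,s-1\}$, so $\nd{d\eta}\le8/s$. Taking first $d=1$ and
then $d=\lfloor s/20\rfloor$, we get $\eta\ll s^{-2}$. For each $k$ some
$|\lambda_{k,j}|$ is at most $2/s$. After changing $t_k$ by an integer, we
therefore have $t_k-\eta a_{k,j}\ll1/s$ for all $j$.

Subtract from $\lambda$ the relation with these coefficients and with
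$\lambda_*=\eta$. We obtain $q'=\sum n_ee'$ with integers
$n_e=\lambda_e+O(1/s)$. Every nonzero $n_e$ satisfies
$|n_e|\le(1+O(1/s))|\lambda_e|$, so $\sum|n_e|<2$. Thus $q'=\pm e'$ for some
$e\in E$. Now $q\mp e$ is a nonzero vector of $\Z^r$, and $g(q)\ge3-1$ by (1) and
\eqref{scale}.

(4) Apply $\tau$ to $\sum a_{k,j}e_{k,j}-e_*=0$. We get a relation \eqref{rel}
whose coefficients have as absolute values the distinct numbers $1$ and
$a_{k,j}$, in some order. If $|u|\ne1$ then $|u|\ge3s$, and two coefficients
differ by at least $3s(s-1)$. This is impossible, since $a_{k,j}\ll s$. Replacing
$\tau$ by $-\tau$ if necessary, we have $u=1$.

For each $k$, the coefficients $a_{k,j}+t_k$ with $j<s$ are then $s$ consecutive
nonzero integers. Their absolute values must be $3ls,\dots,3ls+s-1$ for some $l$.
If they are negative, the coefficient with $j=s$ has absolute value $3ls-k-1$,
which is not on our list. So they are positive, and the last coefficient is
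$3ls+s+k$. This forces $l=k$ and $t_k=0$. Hence every coefficient has kept its
place and its sign, which means that $\tau(e)=e'$ for all $e\in E$.
\end{proof}

\subsection{The fixed block}

\begin{lem}\label{block}
There is $B\in\eM_N(\F)$ with irrational diagonal entries such that
$B:\Z^N\to\T^N$ is injective and the following hold. Here
$\cB=\{\pm Be':e\in E\}\subset\T^N$, and $\delta>0$ is an absolute constant.
\begin{enumerate}
\item $|Bq-p|_2\cdot\max\big(h(q),1.9\big)\ge0.52\sqrt N$ for all $p,q\in\Z^N$
with $q\ne0$.
\item $\nd{b_i}\ge N^{-3}$ for all $b\in\cB$ and all $i$.
\item $\sum_i\min\big(\frac12\nd{b_i-\tilde b_i},\nd{b_i},\nd{\tilde b_i}\big)^2
\ge\delta N$ for distinct $b,\tilde b\in\cB$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a prime $M\in[N^4,2N^4]$ and put $B=(\alpha I+\Gamma)/M$, where the entries
of $\Gamma$ are independent and uniform in $\{0,\dots,M-1\}$. Injectivity follows
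from the irrationality of $\alpha$. We show that (1)--(3) hold with probability
tending to $1$.

If $q\not\equiv0\bmod M$, the coordinates of $Bq\in\T^N$ are independent, and
each is uniform on a coset of $M^{-1}\Z/\Z$. A union bound over $O(N^2)$
coordinates gives (2). Any two of the vectors $e'$ are linearly independent
modulo $M$, so their images under $B$ are independent. Thus in (3) either $b$ and
$\tilde b$ are independent or $\tilde b=-b$. In both cases the summands are
independent and their means are bounded below by an absolute constant.
Hoeffding's inequality gives (3).

For (1), let $\Delta$ and $\mathcal H$ be the unit balls of $|\cdot|_1$ and $h$.
Then $\mathcal H$ contains $\Delta$, and lies in the sum of $\Delta$ and $L+1$
segments of $\ell^1$-length $O(N^2)$. So $\mathcal H$ is covered by $N^{O(1)}$
translates of $2\Delta$. Also $|y|\le2Nh(y)$ for all $y$. We distinguish four
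kinds of $q$.

\emph{Multiples of $M$.} If $q=Mq_1$ then $Bq\equiv\alpha q_1$. Since $\alpha$ is
badly approximable, $|Bq-p|_2\gg1/|q_1|\gg M/(Nh(q))$, and (1) holds. From now on
$q\not\equiv0\bmod M$.

\emph{Small $q$.} The number of $q$ with $h(q)\le\sqrt N$ is at most
$N^{O(1)}(2N+1)^{4\sqrt N}=e^{o(N)}$. Each $\nd{(Bq)_i}^2$ has mean
$1/12+O(1/M)$, and $1/12>0.28^2$. By Hoeffding's inequality, with probability
tending to $1$ all these $q$ satisfy $|Bq-p|_2\ge0.28\sqrt N$ for every $p$. This
suffices, as $0.28\cdot1.9>0.52$.

\emph{Intermediate $q$.} Write $M(Bq-p)=\alpha q+v$, so that
$v\equiv\Gamma q\bmod M$. Call a pair $(q,v)\in\Z^N\times\Z^N$ \emph{short} if
$$|\alpha q+v|_2\,h(q)\le2M\sqrt N.$$
We count short pairs with $R\le h(q)\le2R$, where $R\ge\sqrt N$. Put
$T=R/\sqrt N\ge1$. The unimodular planar lattice
$\{(T(\alpha q+v),q/T):q,v\in\Z\}$ has its minimum bounded below independently of
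$T$, so it has a fundamental domain of bounded diameter. Hence the unimodular
lattice of all $(\alpha q+v,q)\in\R^{2N}$ has a fundamental domain on which the
two components have supremum norms $O(1/T)$ and $O(T)$. Its translates by our
pairs lie in
$$\big\{|x|_2\le O(M\sqrt N/R)\big\}\times\big(2R\mathcal H+O(R\sqrt N)\Delta\big).$$
The two factors have volumes at most $O(M/R)^N$ and $O(R/\sqrt N)^N$. So there
are at most $O(M/\sqrt N)^N$ such pairs. Each of them with $q\not\equiv0$
satisfies $v\equiv\Gamma q$ with probability $M^{-N}$.

Let $u>1$ be a power of $5+2\alpha$ with $u\equiv1\bmod M\cO$ and
$\log u\ll M^2$. The range $\sqrt N\le h(q)\le4uMN$ is covered by $N^{O(1)}$
dyadic intervals. So, with probability tending to $1$, it contains no short pair
with $q\not\equiv0$ and $v\equiv\Gamma q$. In particular (1) holds in this range.

\emph{Large $q$.} Suppose that (1) fails and $h(q)>4uMN$. Put $\xi=\alpha q+v$,
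so that $|\xi|_2h(q)<M\sqrt N$. Choose $k\ge0$ with
$u^{-k}h(q)\in[2MN,2uMN]$, and write $u^k\xi=\alpha q_1+v_1$. Then
$(q_1,v_1)\equiv(q,v)\bmod M$. Since $\bar u=u^{-1}$,
$$q_1=u^{-k}q+\frac{u^k-u^{-k}}{2\alpha}\,\xi .$$
We have $|u^k\xi|_1\le\sqrt N|u^k\xi|_2\le1/2$, so $|h(q_1)-u^{-k}h(q)|\le1$.
Thus $(q_1,v_1)$ is a short pair of the kind just excluded.
\end{proof}

\subsection{A covering lemma}
Fix $B$ as above. Let $\cD\subset\R^N$ be a symmetric rational polytope which
contains the Euclidean ball of radius $0.51\sqrt N$ in its interior and lies in
the ball of radius $0.52\sqrt N$. Put
$$R_w(x)=w\cdot(w-x)\qquad(w,x\in\R^N).$$
The condition $R_w>0$ cuts the point $w$ off from $\cD$. We are going to cut off
all lifts of all points of $\cB$. The next lemma shows that what remains still
covers every other point of the torus. It is proved by randomized rounding.

\begin{lem}\label{cover}
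For every $z\in[0,1)^N$ there are $b\in\cB$ and a point
$x\in\inte\cD$, with $x_i\in\{z_i,z_i-1\}$ for all $i$, such that
\begin{enumerate}
\item $R_w(x)\ge1$ for all lifts $w$ of points of $\cB\ssm\{b\}$;
\item $R_w(x)>0$ for all lifts $w\ne x$ of $b$.
\end{enumerate}
If $z$ is close enough to a point of $\cB$, then $b$ is that point and there are
more than $J$ such points $x$.
\end{lem}

\begin{proof}
Let $X_i$ be independent, equal to $z_i$ with probability $1-z_i$ and to $z_i-1$
with probability $z_i$. Represent each $b\in\cB$ in $(0,1)^N$. Then
$$Y_b:=\min_{w\in b+\Z^N}R_w(X)=\sum_i\gamma_i(X_i),$$
where
$$\gamma_i(x)=\min\big(b_i(b_i-x),\ (1-b_i)(1-b_i+x)\big).$$
Put $d_i=\min(\nd{z_i-b_i},\nd{b_i})$. We claim that
\begin{equation}\label{mean}
\mathbb E\,\gamma_i(X_i)=d_i^2,\qquad|\gamma_i(z_i)-\gamma_i(z_i-1)|=d_i.
\end{equation}
Drop the index $i$. The first expression in $\gamma$ is the minimum exactly when
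$x\ge2b-1$. If $2b-1\le z\le2b$, then $d=|z-b|$, the two values of $\gamma$ are
$b(b-z)$ and $(1-b)(z-b)$, and the mean is $(z-b)^2$. If $z>2b$, then $d=b$ and
the first expression applies at both points. If $z<2b-1$, then $d=1-b$ and the
second applies at both points. Since $\mathbb EX_i=0$, this proves \eqref{mean}.

By Lemma \ref{block}(3), $\mathbb EY_b+\mathbb EY_{\tilde b}\ge\delta N$ whenever
$b\ne\tilde b$. Choose $b$ to minimize $\mathbb EY_b$. If $z$ is close to a point
of $\cB$, then $b$ is that point. All other means are at least $\delta N/2$. Also
$\mathbb E|X|_2^2\le N/4$. By Hoeffding's inequality, $X$ lies in $\inte\cD$ and
satisfies (1) outside an event of probability $e^{-\delta_1N}$, where
$\delta_1>0$ does not depend on $N$ or $z$.

For (2), note first that
\begin{equation}\label{strict}
R_w(w_0)>0\quad\text{if }w_0\in\textstyle\prod_i\{b_i,b_i-1\}\text{ and }
w\in(b+\Z^N)\ssm\{w_0\},
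\end{equation}
because $w_i$ has the sign of $w_i-w_{0,i}$ whenever the latter is nonzero. So
(2) always holds when $z=b$. If $z\ne b$, let $i$ be an index at which
$d=\max_jd_j>0$ is attained. By \eqref{mean} we have $Y_b\le2Nd$. By
\eqref{mean} and Jensen's inequality conditional on $X_i$,
$$\mathbb E\,Y_b^+\ge\max\big(\mathbb EY_b,\ \mathbb E(Y_b-\mathbb EY_b)^+\big)
\ge\max\big(d^2,\ z_i(1-z_i)d\big)\ge\tfrac14\nd{b_i}d.$$
The last step holds because $d<\nd{b_i}/2$ implies $\nd{z_i}\ge\nd{b_i}/2$. Hence
$Y_b>0$ with probability at least $N^{-4}/8$.

All the requirements therefore hold with probability at least $N^{-4}/9$. If $z$
is close to $b$, then $\sum\nd{z_i}\ge\delta N/2$, so no value of $X$ has
probability above $e^{-\delta N/2}$. This gives the last assertion.
\end{proof}

\subsection{Proof of the embedding theorem}

\begin{proof}[Proof of Theorem \ref{embed}]
For $e\in E$ let $C_e$ be $C_k$ if $e=e_{k,0}$, be $\{0\}$ if $e=e_{k,j}$ with
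$j\ge1$, and be $\R^r$ if $e=e_*$. Let $e\ne e_*$. After an integer translation,
$C_e$ contains a point $o\in[0,1]^r\cap\F^r$. To each inequality $\ell\le0$
defining $C_e$ attach the convex function
$$\Phi(x)=\max\big(|x-o|-\tfrac23,\ -\ell(x)\big).$$
The sets $\{\Phi<0\}$ lie in $[-2,2]^r$. Since $C_e$ has diameter less than
$1/3$, the union of their integer translates is exactly the complement of
$C_e+\Z^r$.

Let $W$ be the finite set of lifts of points of $\cB$ which lie in $\cD$. Apply
Lemma \ref{cover} with $z=Be'$, and assign the functions $\Phi$ of $C_e$ to
distinct points $w\in W$ provided by the lemma. Call them $\Phi_w$, and put
$\Phi_{-w}(x)=\Phi_w(-x)$. Do this for every $e\ne e_*$, and call the points
$\pm w$ so used \emph{special}. For all other $w\in W$ put $\Phi_w=0$. For a small
rational $\kappa>0$, let $f$ be the norm with unit ball
$$K=\big\{x:\ f_0(x^0)\le1,\ \ x'\in\cD,\ \
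\kappa\Phi_w(x^0)\le R_w(x')\text{ for all }w\in W\big\}.$$
We have $R_w(0)>0$. So for small $\kappa$ the interior of $K$ is given by the
strict inequalities, and
\begin{equation}\label{fprop}
f(x^0,0)=f_0(x^0),\qquad
f(x)\ge\max\Big(f_0(x^0),\ \frac{|x'|_2}{0.52\sqrt N}\Big).
\end{equation}
We claim that for small $\kappa$, modulo $\Z^{r+N}$,
\begin{equation}\label{uncovered}
\R^{r+N}\ssm\big(\inte K+\Z^{r+N}\big)=\bigcup_{e\in E}\pm\big(C_e\times\{Be'\}\big).
\end{equation}

First let $z'\equiv Be'$. If a translate $x$ of $z$ lies in $\inte K$, then $x'$
is some $w\in W$. Since $R_w(w)=0$, we get $\Phi_w(x^0)<0$, and so
$z^0\notin C_e+\Z^r$. Conversely, if $z^0\notin C_e+\Z^r$, there are a translate
$x^0$ of $z^0$ and a special lift $w$ of $Be'$ with $\Phi_w(x^0)<0$. We have
$R_{\tilde w}(w)>0$ for all other $\tilde w\in W$, so $(x^0,w)\in\inte K$ for
small $\kappa$. The case $z'\equiv-Be'$ is symmetric.

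Now let $z'\notin\cB$. It suffices to find a lift $x'\in\inte\cD$ with
$R_w(x')>0$ for all $w\in W$ and $R_w(x')\ge\mu$ for special $w$, where $\mu>0$
does not depend on $z'$. Indeed, we can then take $x^0\in[0,1]^r$. If $z'$ is near
$b\in\cB$, Lemma \ref{cover} gives more than $J$ lifts of the form $w_0+(z'-b)$,
with $w_0$ as in \eqref{strict}. Choose one for which $w_0$ is not special. The
uniform bound follows from \eqref{strict} and Lemma \ref{cover}(1). Outside a
neighborhood of $\cB$ it follows from the lemma by compactness. This proves
\eqref{uncovered}.

For a given $\kappa$, the statements \eqref{fprop} and \eqref{uncovered} involve
finitely many polytopes over $\F$ and can be checked by an algorithm. So $f$ can
be computed by trying $\kappa=1,\frac12,\frac13,\dots$.

Let $A\in\Bad(f,g)$. For $e\in E$ we have $g(e)=1$, so $Ae$ belongs to the set
\eqref{uncovered}. In particular $(Ae)'\equiv\pm B\sigma(e)'$ for some
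$\sigma(e)\in E$. The map $\sigma$ is injective. Otherwise some
$q=e\pm\tilde e\ne0$ would have $g(q)\le2$ and $Aq\equiv(x^0,0)$ with
$|x^0|\le1/2$; but $f(x^0,0)<1/4$ by \eqref{scale}. Since $E$ generates
$\Z^{r+N}$ and $B:\Z^N\to\T^N$ is injective, the congruence
$(Aq)'\equiv B\tau(q)$ defines a homomorphism $\tau$, to which Lemma
\ref{denom}(4) applies. After replacing $A$ by $-A$ if necessary, we get
$$Ae\in C_e\times\{Be'\}+\Z^{r+N}\qquad\text{for all }e\in E.$$
As $q_k=\sum_{j=0}^se_{k,j}$, it follows that $A\equiv A_0\oplus B$ with
$A_0q_k\in C_k+\Z^r$. By \eqref{fprop} and Lemma \ref{denom}(1),
$A_0\in\Bad(f_0,g_0)$.

Conversely, let $A=A_0\oplus B$ have this form. We check that
$f(Aq-p)g(q)\ge1$ for $q\ne0$. If $q'=0$, use \eqref{fprop} and Lemma
\ref{denom}(1). If $q\in\pm E$, use \eqref{uncovered} and Lemma \ref{denom}(2).
In all other cases $g(q)\ge\max(h(q'),1.9)$ by Lemma \ref{denom}(3), and we use
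\eqref{fprop} and Lemma \ref{block}(1).
\end{proof}

\section{Simulation of machines}\label{secsim}

We now supply the input to Theorem \ref{embed}. Machines will be encoded by the
following kind of symbolic system.

\begin{defn}
A \emph{mirror system} consists of a finite alphabet $\cA$, finitely many
forbidden words, and finitely many \emph{mirror rules} $(a,P^-,P^+,d)$, where
$a\in\cA$, $P^\pm\subset\cA$ and $d\in\Z$. A sequence $\mathbf a=(a_t)_{t\ge1}$
in $\cA$ is \emph{legal} if it contains no forbidden word and, for every rule and
every $t$ with $a_t=a$,
\begin{equation}\label{mirror}
\min\{k\ge1:a_{t+k}\in P^+\}=\min\{1\le k<t:a_{t-k}\in P^-\}+d.
\end{equation}
Here $\min\varnothing=\infty$.
\end{defn}

Let $\vre=5+2\alpha$ and $\beta=\vre^2=97.98\ldots$. The units of $\cO$ are
$\pm\vre^t$, $t\in\Z$, and $\bar\vre=\vre^{-1}$. Identify $\cA$ with the standard
basis of $\R^\nu$, where $\nu=\#\cA$, and put
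$$\theta(\mathbf a)=\sum_{t\ge1}a_t\beta^{-t},\qquad I=[-2/\beta,2/\beta]^\nu.$$
For a word $w$ of length $l$ in $\cA\cup\{0\}$ put
$\Theta_w=\sum_{t\le l}w_t\beta^{-t}+\beta^{-l}I$. These boxes lie in $I$, shrink
when the word is extended, and are disjoint for distinct words of equal length.
If two sequences first differ at place $t$, their images under $\theta$ are at
distance $\asymp\beta^{-t}$.

\begin{prop}\label{realize}
For every mirror system there are $n$, a polyhedral norm $g$ on $\R^n$, and an
injective affine map $A:\R^\nu\to\eM_n(\R)$ defined over $\F$, with the following
property. From any word $w$ in $\cA$ of length at least $2$ one can compute a
polyhedral norm $f$ such that $(\mathbf a,\pm1)\mapsto\pm A(\theta(\mathbf a))$
is a bijection
$$\{\text{legal sequences beginning with }w\}\times\{\pm1\}
\longrightarrow\Bad(f,g)/\eM_n(\Z).$$
\end{prop}

The proof has two steps: we express legality by holes, and holes by norms.

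\subsection{Mirror systems and holes}
A \emph{position} of $\theta\in\R^\nu$ at time $t\in\Z$ is any pair
$$(U,S)=(\beta^t\theta-z,\ \bar z),\qquad z\in\cO^\nu.$$
These are the lifts of the points of an orbit of a hyperbolic automorphism of a
$2\nu$-dimensional torus. A \emph{hole} is a triple $(\cU,F,G)$, defined over
$\F$, where $\cU\subset[-2,2]^\nu$ is a closed box with nonempty interior and
$F,G$ are affine functions on $\R^\nu$. We say that $\theta$ \emph{falls into}
the hole if some position $(U,S)\in\cU\times I$, at a time $t\ge1$, satisfies
$$F(U)+G(S)<0,\qquad F(U)G(S)\le0.$$
We say that $\theta$ \emph{$\eta$-avoids} the hole if every position within
distance $\eta$ of $\cU\times I$, at any time $t\in\Z$, satisfies
\begin{equation}\label{avoid}
F(U)+G(S)\ge\min\big(|F(U)|,|G(S)|\big).
\end{equation}

\begin{lem}\label{holes}
For every mirror system there are finitely many holes and $\eta>0$ such that:
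\begin{enumerate}
\item if $\mathbf a$ is legal, then $\theta(\mathbf a)$ $\eta$-avoids every hole;
\item if $w$ is a nonempty word in $\cA$ and $\theta\in\Theta_w$ falls into no
hole, then $\theta=\theta(\mathbf a)$ for a legal sequence $\mathbf a$ beginning
with $w$.
\end{enumerate}
\end{lem}

\begin{proof}
We use three kinds of holes. In the first two, $F=-1$ and $G=0$.
\begin{enumerate}
\item[(i)] Boxes whose union is the closure of
$[-2,2]^\nu\ssm\bigcup_{a\in\cA\cup\{0\}}(a+I)$.
\item[(ii)] The boxes $\beta\Theta_v$, where $v$ is a forbidden word or a word
$a0$ with $a\in\cA$.
\item[(iii)] For each rule $(a,P^-,P^+,d)$, two holes with $\cU=a+I$. Put
$$\lambda^+(U)=\sum_{b\in P^+}(U-a)_b,\qquad
\lambda^-(S)=\beta^{-d}\sum_{b\in P^-}S_b,$$
and take $(F,G)=(-\lambda^+,10\lambda^-)$ and $(F,G)=(10\lambda^+,-\lambda^-)$.
\end{enumerate}

Extend sequences by $a_t=0$ for $t\le0$. The choice
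$z=\sum_{j<t}a_j\beta^{t-j}$ gives the position
$$U_t=\sum_{k\ge0}a_{t+k}\beta^{-k},\qquad S_t=\sum_{k\ge1}a_{t-k}\beta^{-k}\in I$$
of $\theta(\mathbf a)$. Suppose $a_t=a$, and let $k^+$ and $k^-$ be the left and
right sides of \eqref{mirror}. At this position,
\begin{equation}\label{size}
\beta^{-k^\pm}\le\lambda^\pm\le1.02\,\beta^{-k^\pm},
\end{equation}
where $\beta^{-\infty}=0$.

(1) Take $\eta<1/200$. A position at time $t$ within $\eta$ of some $\cU\times I$
differs from $(U_t,S_t)$ by $(-z,\bar z)$ with $|z|\le4$ and $|\bar z|\le1/20$.
Hence $z=0$. The points $U_t$ of legal sequences stay at a positive distance from
the boxes (i) and (ii), and from $a+I$ when $a_t\ne a$. Take $\eta$ smaller than
these distances. In the remaining case $k^+=k^-$, and \eqref{size} gives
\eqref{avoid}.

(2) Suppose $\theta\in\Theta_{a_1\dots a_{t-1}}$, which is true for $t=1$. With
$z$ as above, $\beta^t\theta-z\in[-2,2]^\nu$ and $\bar z\in I$. Because of the
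holes (i), $\beta^t\theta-z\in a_t+I$ for some $a_t\in\cA\cup\{0\}$. That is,
$\theta\in\Theta_{a_1\dots a_t}$. By induction $\theta=\theta(\mathbf a)$, and
$\mathbf a$ begins with $w$. The holes (ii) exclude zeros and forbidden words. If
a mirror rule failed, then by \eqref{size} one of $\lambda^\pm$ would exceed ten
times the other, and $\theta$ would fall into a hole (iii).
\end{proof}

\subsection{Holes and norms}
Fix holes $(\cU_i,F_i,G_i)$, $1\le i\le H$, and $\eta>0$. Put $\rho=2\nu+H$. For
$y\in\R^\rho$ let $\Sigma y$ be the sum of the last $H$ coordinates. For
$q,v\in\R^\rho$ define
$$T_\theta(q,v)=\big(2(\Sigma v)\theta,\ -2\alpha(\Sigma q)\theta,\ 0\big)
\in\R^\nu\times\R^\nu\times\R^H,$$
and let $A_0(\theta)$ be the $2\rho\times2\rho$ matrix given by
\begin{equation}\label{family}
A_0(\theta)(q,v)=\big(\alpha q+T_\theta(q,v),\ \alpha v+\alpha T_\theta(q,v)\big).
\end{equation}

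\begin{lem}\label{norms}
There are polyhedral norms $f_0,g_0$ on $\R^{2\rho}$ such that the following
holds for all $\theta\in I$. If $\theta$ $\eta$-avoids every hole, then
$A_0(\theta)\in\Bad(f_0,g_0)$. If $\theta$ falls into some hole, then
$A_0(\theta)\notin\Bad(f_0,g_0)$.
\end{lem}

\begin{proof}
We first solve a problem over $\cO$ and then pass to $\Z$. For
$\xi=\alpha q+v=(\zeta,\tilde\zeta,\omega)\in\cO^\nu\times\cO^\nu\times\cO^H$ put
$$x(\xi)=\xi+T_\theta(q,v)
=\big(\zeta+(\Sigma\bar\xi+\Sigma\xi)\theta,\
\tilde\zeta+(\Sigma\bar\xi-\Sigma\xi)\theta,\ \omega\big).$$

\emph{Step 1: two norms on $\R^\rho$.} Let $\mathbf e_i$ be the standard basis of
$\R^H$, and let $\sigma>0$ be a small rational. Write points of $\R^{2\nu}$ as
$x=(U+V,U-V)$ or as $y=(-S,-\tilde S)$, and put
\begin{align*}
X_i&=\{x:U\in\cU_i,\ V\in I\},&\varphi_i(x)&=1+\sigma F_i(U),\\
Y&=\{y:S,\tilde S\in I\},&\psi_i(y)&=1+\sigma G_i(S).
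\end{align*}
Let the unit ball of $f_1$ be the convex hull of all points
$\pm(x,\mathbf e_i)/\varphi_i(x)$ with $x\in X_i$. Let that of $g_1$ be the convex
hull of all points $\pm(y,\mathbf e_i)/\psi_i(y)$ with $y\in Y$. These are
polytopes over $\F$ with nonempty interior. For small $\sigma$ they have the
following properties.
\begin{enumerate}
\item[(a)] $f_1(x,\omega)\ge|x|/3$ and $g_1(y,\omega)\ge40|y|$. Both norms are at
least $(1-O(\sigma))|\omega|_1$.
\item[(b)] $f_1(x,\mathbf e_i)\ge\varphi_i(x)$ for all $x$, with equality on
$X_i$.
\item[(c)] If $f_1(x,\mathbf e_i)\le1+O(\sigma)$, then $\dist(x,X_i)=O(\sigma)$.
\end{enumerate}
Properties (b) and (c) also hold for $g_1$, $\psi_i$ and $Y$.

Indeed, (a) is checked on the points generating the unit balls. For (b), extend
$\varphi_i$ to a linear form in $(x,\omega_i)$. This form is $\pm1$ on the
generators with index $i$ and is $O(\sigma)$ on the others. For (c), write
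$(x,\mathbf e_i)$ as a combination of points $\pm(x_j,\mathbf e_j)$,
$x_j\in X_j$, with nonnegative coefficients of sum at most $1+O(\sigma)$. The
terms with index $i$ and sign $+$ have total weight at least $1$, so the others
have total weight $O(\sigma)$.

\emph{Step 2: the inequality}
\begin{equation}\label{ineq}
f_1\big(x(\xi)\big)\,g_1(\bar\xi)<1,\qquad\xi\in\cO^\rho\ssm\{0\}.
\end{equation}
Suppose it has a solution. If $\omega=0$, then $x(\xi)=\xi$ and (a) gives a
contradiction. So $\omega\ne0$. Since
$|\omega|_1|\bar\omega|_1\ge\sum_i|\omega_i\bar\omega_i|$, (a) shows that
$\omega$ has exactly one nonzero entry and that this entry is a unit. Up to sign,
$\xi=\vre^{-t}(-z,-\tilde z,\mathbf e_i)$ with $t\in\Z$ and
$z,\tilde z\in\cO^\nu$. The left side of \eqref{ineq} is then
\begin{equation}\label{product}
f_1\big(\beta^t\theta-z+\theta,\ \beta^t\theta-\tilde z-\theta,\ \mathbf e_i\big)
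\cdot g_1\big(-\bar z,\ -\bar{\tilde z},\ \mathbf e_i\big).
\end{equation}
By (a) both factors are $1+O(\sigma)$, so (c) applies. It gives
$|z-\tilde z|\le1/10$ and $|\bar z-\bar{\tilde z}|\le1/10$, whence $z=\tilde z$.
It also shows that the position $(U,S)=(\beta^t\theta-z,\bar z)$ is within
$O(\sigma)$ of $\cU_i\times I$. By (b),
$(1+\sigma F_i(U))(1+\sigma G_i(S))<1$. For small $\sigma$ this implies
$$F_i(U)+G_i(S)<\sigma|F_i(U)G_i(S)|\le\min\big(|F_i(U)|,|G_i(S)|\big).$$
Fix $\sigma$ small enough. Then \eqref{ineq} has no solution if $\theta$
$\eta$-avoids every hole.

If $\theta$ falls into the $i$th hole, take the corresponding $t\ge1$ and $z$,
and put $\xi=\vre^{-t}(-z,-z,\mathbf e_i)$. By (b), the product \eqref{product}
equals $1+\sigma(F_i+G_i)+\sigma^2F_iG_i<1$. For this solution
$|\xi|,|\bar\xi|\ll\vre^t\ll g_1(\bar\xi)$. So there is a rational $\gamma>0$,
independent of $\theta$ and $t$, such that
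\begin{equation}\label{gamma}
\gamma|q|\le g_1(\bar\xi),\qquad\text{where }q=(\xi-\bar\xi)/2\alpha.
\end{equation}

\emph{Step 3: passage to $\Z$.} For a large integer $\Lambda$ put
$$f_0(x_1,x_2)=\max\big(f_1(x_1),\Lambda|x_2-\alpha x_1|\big),\qquad
g_0(q,v)=\max\big(g_1(v-\alpha q),\gamma|q|\big).$$
Let $(x_1,x_2)=A_0(\theta)(q,v)-(p_1,p_2)$, where $q,v,p_1,p_2\in\Z^\rho$ and
$(q,v)\ne0$. By \eqref{family},
$$\chi:=x_2-\alpha x_1=\alpha(v+p_1)-(p_2+6q)\in\cO^\rho.$$
Suppose that $f_0(x_1,x_2)g_0(q,v)<1$. With constants independent of $\Lambda$
and $\theta$, we have $|x_1|,|\chi|\ll1$, and hence $|p_1|\ll|(q,v)|$. Therefore
$|\bar\chi|=|\chi-2\alpha(v+p_1)|\ll|(q,v)|$. If $\chi\ne0$, then
$|\chi|\gg1/|(q,v)|$, so the product is $\gg\Lambda$. For large $\Lambda$ this is
a contradiction.

Thus only the case $\chi=0$ matters, that is, $p_1=-v$ and $p_2=-6q$. In this case
$x_1=x(\xi)$ for $\xi=\alpha q+v$, and
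$$f_0(x_1,x_2)\,g_0(q,v)=f_1\big(x(\xi)\big)\max\big(g_1(\bar\xi),\gamma|q|\big).$$
The lemma follows from Step 2 and \eqref{gamma}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{realize}]
Take the holes of Lemma \ref{holes} and the norms of Lemma \ref{norms}, and put
$r=2\rho$. Let the $q_k$ be the standard basis vectors of $\Z^r$ and their
pairwise differences, and let
$$C_k=\{A_0(\theta)q_k:\theta\in\Theta_w\}.$$
The side of $\Theta_w$ is at most $4\beta^{-3}$, so these polytopes have diameter
less than $10^{-3}$. The number of inequalities needed to define them does not
depend on $w$.

We claim that a matrix $A_0$ with $A_0q_k\in C_k+\Z^r$ for all $k$ is congruent to
$A_0(\theta)$ for a single $\theta\in\Theta_w$. Its $j$th column is congruent to
the $j$th column of $A_0(\theta^j)$ for some $\theta^j\in\Theta_w$. The columns
that depend on $\theta$ form two groups, coming from $\Sigma q$ and from
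$\Sigma v$. Within a group, the columns have the same injective linear part in
$\theta$. The linear parts of the two groups occupy disjoint sets of rows. The
condition on the difference of two such columns $j,l$ is a congruence between
vectors at distance less than $1$, so it is an equality. In both cases it gives
$\theta^j=\theta^l$. This proves the claim.

Apply Theorem \ref{embed} and put $A(\theta)=A_0(\theta)\oplus B$. By Lemmas
\ref{holes} and \ref{norms}, the map in the proposition has the stated image. It
is injective because $\Theta_w$ is small and $B\not\equiv-B$.
\end{proof}

\subsection{Register machines}
A \emph{register machine} has finitely many states, $k$ registers holding
nonnegative integers, and finitely many transitions. A transition $\tau$
specifies an old state, a new state, a set $Z\subset\{1,\dots,k\}$, and a vector
$\delta\in\{0,\pm1\}^k$ with $\delta_i\ge0$ for $i\in Z$. It applies when the
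machine is in the old state and $Z$ is the set of empty registers, and it adds
$\delta$ to the registers. Several transitions may apply, or none. Register
machines can carry out any algorithm \cite{Mi}.

We allow some transitions to be \emph{marked}. We assume that the initial
contents of the registers determine the first transition, and that this
transition is not marked. Fix $Q\in\N$.

We associate a mirror system with the machine. Its letters are the pairs
$(\tau,\mathsf s)$, where the \emph{label} $\tau$ is a transition and the
\emph{symbol} $\mathsf s$ is one of $1,\dots,k,*,k',\dots,1',\#$. There is also an
unlabeled start letter with symbol $\#$. A letter with a marked label comes in $Q$
copies, which the rules do not distinguish. A transition $\tau$ applied to the
contents $(c_1,\dots,c_k)$ is recorded by the \emph{block}
\begin{equation}\label{blockword}
1^{c_1+1}\cdots k^{c_k+1}\ *\ (k')^{c_k+1}\cdots(1')^{c_1+1}\ \#,
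\end{equation}
in which every letter has label $\tau$.

Forbidden words of length at most three impose the following conditions. The start
letter follows no letter. Symbols occur in the cyclic order of
\eqref{blockword}, none is skipped, and $*$ and $\#$ are not repeated. The label
can change only after $\#$. After a labeled $\#$, the next label begins in the
state where the previous one ends. A run of the symbol $i$ has length one if and
only if $i$ belongs to the set $Z$ of its label.

There are two families of mirror rules. Read $0$ and $0'$ as $\#$, and read $k+1$
and $(k+1)'$ as $*$.
\begin{itemize}
\item At $*$, for $0\le i<k$: the distance to the next $i'$ equals the distance
to the last $i$.
\item At a labeled $\#$, for $1\le i\le k$: the distance to the next $i+1$ equals
the distance to the last $(i+1)'$ plus $\delta_1+\dots+\delta_i$, where $\delta$
is the vector of the label.
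\end{itemize}
The first family makes the second half of a block the reflection of the first
half. The second family makes the first half of the next block record the
contents $c+\delta$. In particular, each finite half block is followed by a finite
half block.

Let $w$ consist of the start letter and the first block up to $*$. By induction on
the blocks we obtain the following.

\begin{lem}\label{runs}
The legal sequences beginning with $w$ are exactly the records of the infinite
runs of the machine from the given initial contents, with a free choice among $Q$
copies at each letter whose label is marked. \qed
\end{lem}

The mirror system depends only on the machine and on $Q$. The input of the machine
enters only through $w$. By Proposition \ref{realize}, it therefore affects
neither $n$ nor $g$.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmuniv}]
Take a machine with no marked transitions whose input is the code of a program
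listing words. In its $j$th round it guesses a $j$th bit and runs the program for
$j$ steps. It stops if one of the words listed is a prefix of the string guessed
so far. The guesses are its only nondeterministic steps, so its infinite runs
correspond to the points of $P$. Apply Lemma \ref{runs} and Proposition
\ref{realize}.

Any number of digits of $\theta(\mathbf a)$ can be computed from finitely many
bits. Conversely, the sign and any number of digits, and hence any number of bits,
can be read from a good enough approximation to the matrix. So the bijection is a
homeomorphism, computable in both directions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdim}]
We start with the second assertion. It implies the `if' part, because a computable
sequence with a finite nonnegative lower limit can be truncated to an interval
$[0,D]$ without changing that limit.

Choose $Q$ with $D_0:=\log Q/\log\beta>D$. From $(r_j)$ compute rationals
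$x_j\in(0,1)$ with $|x_j-r_j/D_0|\le1/j$. Build a sequence of bits in stages. At
stage $j$, append one bit, and then append ones or zeros until the frequency of
ones reaches or crosses $x_j$. The running frequency of ones in this computable
sequence has the same lower and upper limits as $r_j/D_0$.

Consider the following deterministic machine. It contains a universal machine,
which produces the bits from the code of their program. Two registers $p_1,p_0$
count the ones and zeros produced so far. A \emph{cycle} moves the contents of
$p_1$ to an auxiliary register and back, using marked transitions. It then does
the same with $p_0$, using unmarked ones. So a cycle has $2p_1+O(1)$ marked and
$2p_0+O(1)$ unmarked transitions. Two more registers $T,T'$ start at $1,0$. In each
\emph{round} the machine does the following.
\begin{enumerate}
\item It performs one step of the universal machine and updates $p_1,p_0$.
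\item While $T>0$, it subtracts $1$ from $T$, adds $2$ to $T'$, and performs a
cycle.
\item While $T'>0$, it subtracts $1$ from $T'$, adds $1$ to $T$, and performs a
cycle.
\end{enumerate}

Let $n_j=p_1+p_0$ and $\phi_j=p_1/n_j$ be the values in round $j$, for large $j$.
Then $n_j\to\infty$ by steps of $0$ or $1$. Hence $\phi_j$ passes through all the
running frequencies from some point on, and $\phi_{j+1}-\phi_j\to0$. Round $j$ has
$\asymp2^j$ cycles. In it $T+T'\asymp2^j$ and all other registers are $O(j)$. So
its blocks have length $\asymp2^j$, and this length varies by $O(1)$ during a
cycle. It follows that round $j$ occupies $\asymp4^jn_j$ letters, that each cycle
occupies $\asymp2^jn_j$ letters, and that the proportion of marked letters in each
cycle is $\phi_j+O(1/n_j)$. The $O(1)$ transitions between cycles do not affect
this estimate.

The lengths of the rounds grow geometrically, and a single cycle is negligible
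compared with the preceding round. Let $\mu(t)$ be the number of marked letters
among the first $t$. We conclude that $\mu(t)/t=\phi_j+o(1)$ for all $t$ in round
$j$.

By Lemma \ref{runs} and Proposition \ref{realize}, $\Bad(f,g)$ is a countable
union of bi-Lipschitz copies of a space of sequences. This space has $Q$ free
choices at each marked place and none elsewhere, and sequences first differing at
place $t$ are at distance $\beta^{-t}$. The uniform measure gives each cylinder of
length $t$ the mass $Q^{-\mu(t)}$. At every point its lower and upper local
dimensions are therefore
$$D_0\liminf_{t\to\infty}\frac{\mu(t)}t=\liminf_{j\to\infty}r_j,\qquad
D_0\limsup_{t\to\infty}\frac{\mu(t)}t=\limsup_{j\to\infty}r_j.$$
These are the Hausdorff and packing dimensions of the space
\cite[Proposition 2.3]{F}.

It remains to prove the `only if' part. Let $X=\Bad_{m,n}(c)\cap[0,1]^{mn}$. The
complement of $X$ is a union of open semialgebraic sets which an algorithm can
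list. By compactness and Tarski's decision procedure, we can list all finite
covers of $X$ by open rational cubes.

Number the pairs $(s,l)$ with $s\in\Q_{>0}$ and $l\in\N$. Say that a pair is
\emph{refuted} if one of these covers has
$\sum(\operatorname{diam})^s<1/l$. Then $\dim X$ is the supremum of $0$ and of the
numbers $s$ in unrefuted pairs. There are infinitely many refuted pairs. Let
$i_1,i_2,\dots$ be a computable list of their indices, without repetition. Let
$r_t$ be the largest $s$ among the pairs whose index is less than $i_t$ and is not
one of $i_1,\dots,i_t$, and let $r_t=0$ if there is no such pair. Since
$i_t\to\infty$, we have $\liminf r_t\ge\dim X$. For infinitely many $t$ all later
indices exceed $i_t$, and for these $t$ we have $r_t\le\dim X$. Thus
$\dim X=\liminf r_t$.
\end{proof}

\end{document}
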